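\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}\newcommand{\N}{\mathbb N}\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}\newcommand{\cG}{\mathcal G}\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}\newcommand{\cH}{\mathcal H}
\newcommand{\tm}{\mathtt m}\newcommand{\tp}{\mathtt p}\newcommand{\te}{\mathtt e}\newcommand{\tq}{\mathtt q}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ad}{ad}

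\title{KAM tori with prescribed energy transfer\\ for the quintic NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the quintic nonlinear Schr\"odinger equation on the circle, with either sign. Every continuous evolution of the distribution of kinetic energy over the wave numbers $|k|$ is shown to occur, to any accuracy and after a dilation of $k$, on Cantor families of small, linearly stable KAM tori. In particular, for each $s>0$, $s\ne1$, the $H^s$ norm along such a torus can follow any prescribed positive profile, and can oscillate for all times between an arbitrarily small and an arbitrarily large value.
\end{abstract}

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{nls}
-i\partial_tu+\partial_{xx}u=\sigma|u|^4u,\qquad x\in\T=\R/2\pi\Z,\quad \sigma=\pm1 .
\end{equation}
It is Hamiltonian and preserves the mass $\sum|u_k|^2$ and the momentum $\sum k|u_k|^2$, where $u=\sum u_ke^{ikx}$. We write $\|u\|_{H^s}^2=\sum(1+|k|^{2s})|u_k|^2$.

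KAM theory for NLS on the circle usually produces small deformations of tori of the linear equation, on which the actions $|u_k|^2$ are almost constant. We refer to \cite{KP,CY}, to \cite{LY} for \eqref{nls}, and to \cite{BP} for tori of full dimension. The quintic nonlinearity, however, has nontrivial resonances. Gr\'ebert and Thomann \cite{GT} used one of them to obtain a periodic exchange of energy among four modes over long times, and Haus and Thomann \cite{HT} superposed several such beatings. Haus and Procesi \cite{HP} then proved that the beating of the modes $k\pm1,k\pm2$ persists for all times, on linearly stable KAM tori of dimension four. This is the work closest to ours. Unstable tori for \eqref{nls} are found in \cite{Ng}, and chaotic exchanges over long times, for other equations, in \cite{GGMP}.

In \cite{GT,HT,HP} the energy stays within clusters of neighbouring modes, so the $H^s$ norm varies at most by a factor depending on $s$. Transfers between distant scales are obtained for NLS on $\T^2$ in \cite{CKSTT,GK,HP2,Ch}. The scheme of \cite{CKSTT} follows a chain of unstable objects, and Appendix C of \cite{HP2} explains why it does not carry over to the circle. We prove that, for \eqref{nls}, transfers of any size and with any prescribed history take place on linearly stable tori.

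\paragraph{Main results and strategy of the paper.}
We need two definitions.

\begin{definition}
A \emph{linearly stable KAM torus} with rationally independent frequency $\omega\in\R^n$ is an analytic embedding $\varphi\mapsto u(\varphi,\cdot)$ of $\T^n$ into a space of analytic functions, with two properties. The functions $u(\varphi+\omega t,x)$ solve \eqref{nls}. In suitable symplectic coordinates $(\varphi,y,z,\bar z)$ the torus is $\{y=z=0\}$ and the Hamiltonian is, up to a constant,
\[
\omega\cdot y+\sum_b\langle\Omega_bz_b,z_b\rangle+O(|y|^2+|y|\|z\|+\|z\|^3),
\]
where the $\Omega_b$ are constant Hermitian matrices of bounded size.
\end{definition}

\begin{definition}
A \emph{spectral path} is a weakly continuous family $(\mu_\tau)_{\tau\in[0,1]}$ of positive measures, supported in a fixed compact subset of $(0,\infty)$, with $\int k^2\,d\mu_\tau(k)=1$. A \emph{test function} is a continuous $\psi:[0,\infty)\to\R$ of polynomial growth with $\psi(0)=0$.
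\end{definition}

\begin{theorem}\label{main}
Let $(\mu_\tau)$ be a spectral path, $\Psi$ a finite set of test functions and $\delta>0$. There are $n,N_0\in\N$, constants $c,C,\e_0>0$ and a ball $\cO\subset\R^n$ with the following property. For every $N\in N_0\N$ and $0<\e<\e_0$ there is $\cO_\e\subset\cO$ with $|\cO\setminus\cO_\e|\le C\e^{1/24}$ such that, for each $\xi\in\cO_\e$, equation \eqref{nls} has a linearly stable KAM torus $u(\varphi,\cdot)$ of mass at most $C\e^{1/2}$ satisfying
\begin{equation}\label{spectrum}
\Big|\,c\,\e^{-1/2}\sum_{k\in\Z}\psi\Big(\frac{|k|}N\Big)|u_k(\varphi)|^2-\int\psi\,d\mu_{|\varphi_0|/\pi}\Big|<\delta
\end{equation}
for all $\psi\in\Psi$ and all $\varphi=(\varphi_0,\dots,\varphi_{n-1})\in[-\pi,\pi]^n$. Its frequency is $\omega=\omega^0+\sigma\e(\xi+O(\e^{3/4}))$, where $\omega^0\in\{0\}\times\Z^{n-1}$ depends only on $N$.
\end{theorem}

Thus every solution on the torus runs through the given path, forwards and backwards, for all times. Since $\e_0$ does not depend on $N$, we also control the absolute size of the Sobolev norms.

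\begin{corollary}\label{cor}
Let $s>0$, $s\neq1$, let $F:[0,1]\to(0,\infty)$ be continuous and let $\delta>0$. There are $T>0$ and a solution of \eqref{nls}, of mass less than $\delta$ and lying on a linearly stable KAM torus, such that
\[
\big|\,\|u(t)\|_{H^s}-F\big(\operatorname{dist}(t/T,2\Z)\big)\big|<\delta\qquad\text{for all }t\in\R .
\]
In particular, $\inf_t\|u(t)\|_{H^s}$ can be arbitrarily small while $\sup_t\|u(t)\|_{H^s}$ is arbitrarily large.
\end{corollary}

The two hypotheses are dictated by the conservation laws. The energy forces $\int k^2d\mu_\tau$ to be constant, and mass and energy exclude $s=0$ and $s=1$. Unlike in \cite{HP}, the dimension $n$ is large and not explicit. We prescribe the distribution of $|k|$ only, not that of the sign of $k$.

As in \cite{HP}, the proof consists of a normal form, Proposition \ref{nf}, and a KAM theorem, Proposition \ref{kam}. The new part is the choice of the tangential sites and the dynamics of the resonant Hamiltonian on them.

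\begin{enumerate}
\item We attach resonances to the edges of a graph, whose nodes are modes with very small actions. A flow along an edge feeds two modes of nearly opposite wave numbers. The graph is a wheel, and each spoke stores one of the spectra $\mu_\tau$.
\item The action-preserving part of the resonant Hamiltonian is strictly concave along each edge, and this normally stops the transfer. We cancel this twist by a second resonance among modes of low wave number. Such modes are invisible in \eqref{spectrum}, so they may carry large actions.
\item We lock the phases along a spanning tree. The rim of the wheel then becomes a slow clock, which moves the energy adiabatically from each spoke to the next.
\end{enumerate}

The second device is analogous to a Feshbach resonance, and the third to a Josephson array driven by adiabatic passage. The remaining tools are variants of known ones. Designing resonant sets goes back to \cite{CKSTT}, and non-square conditions on the sites appear in \cite{HT}. The reduction of the normal modes by phase shifts and Floquet theory follows \cite{PP,HP}. Lemma \ref{fast} is in the spirit of \cite{GL,KW}. The KAM scheme is that of \cite{Po,HP}, with blocks as in \cite{CY} and a norm like that of \cite{FG}. We include its proof because we need uniformity in $N$.

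\section{Functional setting and main Propositions}

\subsection{Functional setting}
Let $\ell^1_\varrho$, $\varrho\ge0$, be the convolution algebra with norm $\sum|u_k|e^{\varrho|k|}$. After replacing $u$ by $(3\e)^{1/4}u$, equation \eqref{nls} reads $\dot u_k=i\partial_{\bar u_k}\cH$, where
\[
\cH=H^{(2)}+\sigma\e\sum_{k_1+k_2+k_3=k_4+k_5+k_6}u_{k_1}u_{k_2}u_{k_3}\bar u_{k_4}\bar u_{k_5}\bar u_{k_6},\qquad H^{(2)}=\sum k^2|u_k|^2 .
\]

Near a torus we use variables $(\varphi,y)\in\T^n\times\R^n$ and $z_j^+=z_j$, $z_j^-=\bar z_j$. These carry \emph{charges}, which record mass, momentum and energy. The charges consist of a linear map $\tq=(\tm,\tp,\te):\Z^n\to\Z^3$ and, for each normal mode $j$, a triple $\tq_j=(\tm_j,\tp_j,\te_j)$ equal to $0$ or to $(1,k,k^2)$ for some $k\in\Z$. The normal modes are grouped into \emph{blocks} $b$, on which $\tq_j$ is constant. We assume, for some $d$ and $N$:

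\begin{itemize}
\item[(H)] $|\tp(\ell)|\le dN|\ell|$. Outside a set of at most $d$ \emph{exceptional} modes, which includes those of charge $0$, each mode has a momentum that no other mode has.
\end{itemize}

The monomial $e^{i\ell\cdot\varphi}y^hz_{j_1}^\pm\cdots z_{j_q}^\pm$ has degree $2|h|+q$ and charge $\tq(\ell)\pm\tq_{j_1}\pm\dots\pm\tq_{j_q}$. It is \emph{admissible} if its mass and momentum vanish, and we denote its energy by $\mathtt E\in\Z$. The monomials $1$, $y_i$, and $z_j\bar z_{j'}$ with $j,j'$ in one block are called \emph{normal}.

Consider a series $F$ of admissible monomials, with coefficients $F_{\ell,h,\mathbf j}(\xi)$ symmetric in the $q$ signed indices $\mathbf j$ and Lipschitz in $\xi\in\cO$. For a fixed $r>0$ we set
\[
|F|_s=\sum_{\ell,h,q}e^{s(|\ell|+2|h|+q)}\,r^{2|h|+q}\sup_{\mathbf j}|F_{\ell,h,\mathbf j}|^{\cO},\qquad |f|^\cO=\sup_\cO|f|+\operatorname{Lip}_\cO f .
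\]
Given $s_0>0$, we put $\varrho=s_0/(8dN)$, $\|z\|=\sum e^{\varrho|\tp_j|}|z_j|$ and
\[
\mathcal D=\{|\operatorname{Im}\varphi|<s_0/4,\ |y|<r^2,\ \|z\|+\|\bar z\|<r\}.
\]
We write $\mathcal D/2$ for the domain with these three bounds halved.

\subsection{Main Propositions}

\begin{proposition}\label{nf}
Given $(\mu_\tau)$, $\Psi$, $\delta$, there are $n,d,N_0\in\N$, positive constants $c_1,C,M,\alpha,s_0,r,\e_0$ and a closed ball $\cO\subset\R^n$ as follows. For $N\in N_0\N$, $0<\e<\e_0$ and $\xi\in\cO$ there are charges satisfying {\rm(H)}, independent of $\e,\xi,\ell_0$, and analytic symplectic coordinates $\Xi:\mathcal D\to\ell^1_\varrho\times\ell^1_\varrho$, bounded by $C$, such that:
\begin{itemize}
\item[(i)] $v=\Xi(\varphi,0,0)$ satisfies $\big|c_1\sum\psi(|k|/N)|v_k|^2-\int\psi\,d\mu_{|\varphi_0|/\pi}\big|<\delta/2$ for $\psi\in\Psi$.
\item[(ii)] Up to a constant, $(\sigma\e)^{-1}\cH\circ\Xi=\cN+R+W$, where
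\[
\cN=(\sigma\e)^{-1}\Big(\te(y)+\sum_j\te_j|z_j|^2\Big)+\xi\cdot y+\sum_b\Theta_b(\xi)|z_b|^2,\qquad|\Theta_b|^\cO\le M .
\]
Here $R$ has degree at most $2$ and $|R|_{s_0}\le C\e$, while $W$ has only terms of degree at least $3$ and $|W|_{s_0}\le C$.
\item[(iii)] Take an admissible monomial of degree at most $2$ that is not normal and has $\mathtt E=0$, $|\ell|\le8(M+1)$. Its divisor $\ell\cdot\xi\pm\Theta_b\pm\Theta_{b'}$, with one term $\Theta$ for each factor $z^\pm$, has modulus at least $\alpha$ on $\cO$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{kam}
Assume {\rm(H)}, {\rm(ii)} and {\rm(iii)}. For small $\e$ there is $\cO_\e\subset\cO$ with $|\cO\setminus\cO_\e|=O(\e^{1/24})$ and, for $\xi\in\cO_\e$, an analytic symplectic map $\Phi:\mathcal D/2\to\mathcal D$, $O(\e^{3/4})$-close to the identity, such that
\[
(\cN+R+W)\circ\Phi=\cN_\infty+W_\infty .
\]
Here $\cN_\infty-\cN$ is a real combination of normal monomials with norm $O(\e^{3/4})$, and $W_\infty$ has only terms of degree at least $3$. The frequency of $\cN_\infty$ is rationally independent. The threshold for $\e$ and all constants depend only on $n,d,C,M,\alpha,s_0,r,\cO$.
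\end{proposition}

These statements are proved in Subsections \ref{proofnf} and \ref{proofkam}.

\subsection{Proof of Theorem \ref{main} and Corollary \ref{cor}}
Take $u(\varphi)=(3\e)^{1/4}\,\Xi\circ\Phi(\varphi,0,0)$. By the two Propositions this is a linearly stable KAM torus with the stated frequency, and $(3\e)^{-1/4}u-v=O(\e^{3/4})$ in $\ell^1_\varrho$. Since $|\psi(|k|/N)|\le C'e^{2\varrho|k|}$ with $C'$ independent of $N$, item (i) gives \eqref{spectrum} with $c=c_1/\sqrt3$.

For the Corollary, define $k_\tau>0$ by $k_\tau^{2s-2}=F(\tau)^2$, and let $\mu_\tau$ be the point mass $k_\tau^{-2}$ at $k_\tau$. Apply the Theorem with $\psi(k)=k^{2s}$, $N$ large and $\e^{1/2}=cN^{-2s}$. Then $\sum|k|^{2s}|u_k(\varphi)|^2$ is as close as we wish to $F(|\varphi_0|/\pi)^2$, and the mass tends to zero as $N\to\infty$. Take $\varphi=\omega t$ and $T=\pi/|\omega_0|$. \qed

\section{Birkhoff normal form}\label{birk}

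One Birkhoff step, as in \cite{GT,HP}, transforms $\cH$ into
\begin{equation}\label{bnf}
H^{(2)}+\sigma\e Z+O(\e^2),\qquad Z=\sum_{\substack{k_1+k_2+k_3=k_4+k_5+k_6\\k_1^2+k_2^2+k_3^2=k_4^2+k_5^2+k_6^2}}u_{k_1}u_{k_2}u_{k_3}\bar u_{k_4}\bar u_{k_5}\bar u_{k_6}.
\end{equation}
The divisors are nonzero integers. Hence, on any fixed ball of $\ell^1_\varrho$, the transformation is $O(\e)$-close to the identity and the remainder is analytic, with bounds uniform in $\varrho$. Mass and momentum are preserved.

\subsection{The model}
Let $\cG$ be a finite connected simple graph, each edge $e$ being oriented from a node $e^-$ to a node $e^+$. The set $\cM$ of \emph{modes} consists of the nodes, one further mode $o$, and nine modes $a_e,b_e,c_e,d_{e,1},\dots,d_{e,6}$ for each edge. Identifying modes with basis vectors of $\Z^\cM$, we put
\[
\ell_e=(a_e+b_e-c_e)-(e^-+d_{e,1}-e^+),\qquad
\ell'_e=(d_{e,2}+d_{e,3}-d_{e,5})-(d_{e,1}+d_{e,6}-d_{e,4}).
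\]
These \emph{generators} span a lattice $\Gamma$. Each has the form $(j_1+j_2-j_3)-(i_1+i_2-i_3)$, where the \emph{private} modes $j_1,j_2,j_3$ occur in no other generator. The modes that are not private are called \emph{free}. In particular $\Z^\cM/\Gamma$ is torsion free. With $u_j=\sqrt{I_j}e^{i\theta_j}$ and $L=\sum I_j$, the model Hamiltonian is
\begin{equation}\label{model}
Z_\cG=6L^3-9L\sum_jI_j^2+4\sum_jI_j^3+72\sum_{\ell\ \rm generator}\ \Big(\prod_{\ell_j\ne0}I_j\Big)^{1/2}\cos(\ell\cdot\theta).
\end{equation}

\subsection{The tangential sites}
We assign a wave number $k_j$ to each mode. The parameters are the $k_i$ of the free modes and one number $t\neq0$ for each generator. For that generator we set
\begin{equation}\label{param}
\begin{gathered}
A=k_{i_1}+k_{i_2}-k_{i_3},\qquad t'=(k_{i_1}-k_{i_3})(k_{i_2}-k_{i_3})/t,\\
k_{j_1}=A-t',\qquad k_{j_2}=A-t,\qquad k_{j_3}=A-t-t' .
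\end{gathered}
\end{equation}
Let $\tq(\ell)=(\tm,\tp,\te)(\ell)=\sum\ell_j(1,k_j,k_j^2)$. The identity $(x+y-z)^2-(x^2+y^2-z^2)=2(x-z)(y-z)$ shows that $\tq$ vanishes on $\Gamma$.

\begin{lemma}\label{arith}
For every $C_*$, the rational parameter values for which the following hold, for all $\ell\in\Z^\cM$ with $|\ell|\le C_*$, are dense in the real ones.
\begin{itemize}
\item[(A1)] If $\tp(\ell)=0$, then $\ell\in\Gamma$. In particular the $k_j$ are distinct if $C_*\ge2$.
\item[(A2)] If $\tm(\ell)=\nu\in\{1,2\}$ and $X_1,\dots,X_\nu\in\Q$ satisfy $\sum X_i=\tp(\ell)$ and $\sum X_i^2=\te(\ell)$, then every $X_i$ is one of the $k_j$.
\end{itemize}
\end{lemma}

\begin{proof}
We first prove both statements in the field of rational functions of the parameters, with the $X_i$ in that field. Modulo $\Gamma$ we may assume $\ell_{j_3}=0$ for each generator. If $\tp(\ell)=0$, the coefficients of $t^{\pm1}$ give $\ell_{j_1}=\ell_{j_2}=0$, and then $\ell=0$. This is (A1).

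For (A2) it suffices to show that one $X_i$ equals some $k_j$, since for $\nu=2$ we can then apply the case $\nu=1$ to $\ell-j$. We use the following fact. If at most two elements $\beta_i$ of an ordered field satisfy $\sum\beta_i=\sum\beta_i^2\in\Z$, then each $\beta_i$ is $0$ or $1$.

Suppose first that $\ell$ involves only free modes. The $X_i$ are integral over the polynomial ring in the free $k_j$, so they are polynomials, and they are linear forms because $\sum X_i^2$ is a quadratic form. Their coefficients are $0$ or $1$ by the fact above. Since $\sum X_i^2$ has no mixed terms and $\tm(\ell)=\nu$, each $X_i$ is a single $k_j$.

Otherwise $(\ell_{j_1},\ell_{j_2})\neq0$ for some generator. Subtract its $A$ from all the $k_j$ and $X_i$, which preserves the equations. Up to terms independent of $t$, we have $\tp(\ell)=-\ell_{j_1}t'-\ell_{j_2}t$ and $\te(\ell)=\ell_{j_1}t'^2+\ell_{j_2}t^2$. By integrality the $X_i$ are Laurent polynomials in $t$, over the field of rational functions of the other parameters. This field can be ordered, so comparing extreme degrees gives $X_i=\chi_i-\alpha_it'-\beta_it$. Comparing coefficients,
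\[
\alpha_i,\beta_i\in\{0,1\},\qquad\sum\alpha_i=\ell_{j_1},\qquad\sum\beta_i=\ell_{j_2},\qquad\sum\alpha_i\chi_i=\sum\beta_i\chi_i=0 .
\]
If $\ell_{j_1}$ or $\ell_{j_2}$ equals $1$, the corresponding $\chi_i$ vanishes and $X_i\in\{k_{j_1},k_{j_2},k_{j_3}\}$. If not, both lie in $\{0,2\}$ and $\chi_1+\chi_2=0$. Then $\tp(\ell)=2k_j$ for a private mode $j$, so $\ell-2j\in\Gamma$ by (A1), and $X_1=X_2=k_j$.

It remains to specialize. The conditions to be imposed are that finitely many nonzero rational functions do not vanish, and that finitely many discriminants $2\te(\ell)-\tp(\ell)^2$, which are not squares in the function field, do not take square values. By Hilbert's irreducibility theorem with real approximation \cite[Chapter 3]{Se}, the rational points satisfying finitely many such conditions are dense in the real points.
\end{proof}

Conditions (A1) and (A2) are invariant under dilation. For $g\in\Z^\cM/\Gamma$ let $Z_g=9\sum u_{j_1}u_{j_2}\bar u_{j_3}\bar u_{j_4}$, summed over all quadruples of modes with $j_1+j_2-j_3-j_4\in g$.

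\begin{lemma}\label{structure}
Let $\cS=\{k_j\}\subset\Z$ satisfy {\rm(A1)} and {\rm(A2)} with $C_*\ge6$, and write $u_j$ for $u_{k_j}$. Up to terms that are at least cubic in the $u_k$ with $k\notin\cS$,
\[
Z=Z_\cG+\sum_gZ_g\sum u_k\bar u_{k'},
\]
where the inner sum is over $k,k'\notin\cS$ with $k'-k=\tp(g)$ and $k'^2-k^2=\te(g)$. For $g\ne0$ with $Z_g\neq0$ it has at most one term.
\end{lemma}

\begin{proof}
By (A1), a resonance within $\cS$ defines a vector $\ell\in\Gamma$ with $\sum|\ell_j|\le6$. Each generator has three private modes and two generators share at most one mode, so $\pm\ell$ is zero or a generator. These two cases give the terms of \eqref{model}. Condition (A2) excludes resonances with exactly one site outside $\cS$, and those with exactly two such sites on the same side. The last assertion holds because $\tp(g)\neq0$.
\end{proof}

\subsection{The wheel}\label{wheel}
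Choose $m\ge3$ large. Approximating $\mu_{j/m}$ by equal point masses, we find $Y>0$ and, for $0\le j\le m$, finite families $(\alpha_e)_{e\in\cE_j}$ of at least two positive numbers with $2\sum\alpha_e^2=Y$ and
\begin{equation}\label{atoms}
\Big|\frac2Y\sum_{e\in\cE_j}\psi(\alpha_e)-\int\psi\,d\mu_\tau\Big|<\frac\delta4\qquad\text{for }\psi\in\Psi,\ \ \Big|\tau-\frac jm\Big|\le\frac2m .
\end{equation}
From now on $\cG$ is the following graph. The \emph{rim} is an oriented cycle $T_0\to T_1\to\dots\to T_m\to T_0$. The \emph{spoke} $j$ is an oriented path with edge set $\cE_j$ from a common hub to $T_j$.

We fix reference wave numbers. Let $k_{T_j}=\bar k$ be large, and let $k_{e^-}^2=k_{e^+}^2+2\alpha_e^2$, $k_{e^-}>0$, along the spokes. This is consistent at the hub. The other free wave numbers are $0$. For the generator $\ell_e$ of a spoke edge we have $A=k_{e^-}-k_{e^+}$, and we let $t,t'$ be the roots of $X^2-AX-Ak_{e^+}$. Then $k_{c_e}=0$, $k_{a_e}=t$ and $k_{b_e}=t'$. As $\bar k\to\infty$ we have $A\to0$ and $Ak_{e^+}\to\alpha_e^2$, so $|k_{a_e}|,|k_{b_e}|\to\alpha_e$. We fix $\bar k$ so large that \eqref{atoms} holds with $\psi(|k_{a_e}|)+\psi(|k_{b_e}|)$ in place of $2\psi(\alpha_e)$.

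Call \emph{high} the nodes and the modes $a_e,b_e$ of the spokes, and \emph{low} all other modes. For the remaining generators $A=t'=0$, and we may take $t$ as small as we wish. Thus Lemma \ref{arith} provides sites whose high wave numbers are arbitrarily close to the reference values and whose low wave numbers are arbitrarily close to $0$.

\section{The invariant subspace}

We now study $Z_\cG$, which does not depend on the wave numbers. The class $K$ of $I$ modulo $\R\Gamma$ is conserved. Choosing an affine section $I^K$ and writing
\[
I=I^K+\sum f_e\ell_e+\sum f'_e\ell'_e,\qquad\theta_e=\ell_e\cdot\theta,\qquad\theta'_e=\ell'_e\cdot\theta,
\]
we obtain a reduced system in the conjugate pairs $(f_e,\theta_e)$, $(f'_e,\theta_e')$, with parameters $K$.

Consider any analytic Hamiltonian on an open subset of $\R^\nu\times\T^\nu$, depending on parameters $K$. Suppose that a periodic orbit has the multiplier $1$ with algebraic multiplicity two. It then belongs to an analytic family, parametrized by $K$ and by the action $E$, the integral of the Liouville form divided by $2\pi$. Let $h(K,E)$ be the energy of this family, and let $\varphi_0\in\T$ be the normalized time along the orbits.

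\begin{definition}
Such an orbit is \emph{good} if its other multipliers are simple and of modulus one, and $\det\nabla^2h\neq0$.
\end{definition}

Good orbits persist under small analytic perturbations. The notion is unaffected by affine changes of $K$ or of the section, by adding an affine function of $K$ to the Hamiltonian, and by multiplying the Hamiltonian or the symplectic form by a constant. Our goal is the following.

\begin{proposition}\label{orbit}
For every small $\kappa>0$ there are $\eta>0$ and a good orbit of $Z_\cG$ along which all actions are positive and:
\begin{itemize}
\item $I_j<2\kappa\eta$ for the nodes and for the modes $a_e,b_e$ of the spoke $0$;
\item $I_{a_e}/\eta$ and $I_{b_e}/\eta$ are within $\kappa$ of $\bar p_j(\varphi_0)$ for $e\in\cE_j$, $j\ge1$.
\end{itemize}
Here $\bar p(\varphi_0)$ is a probability vector supported on the $j$ with $\big|j/m-|\varphi_0|/\pi\big|\le2/m$.
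\end{proposition}

We prove it by applying the next Lemma three times.

\subsection{Fast oscillators}
Below, $\mathbb J$ denotes the standard symplectic matrix.

\begin{lemma}\label{fast}
Let $H_\eta(X,\zeta;K)$ be analytic in $X,\zeta,K$ and in a fractional power of $\eta$, up to $\eta=0$. Let the symplectic form be the sum of the standard form in $X$ and $\eta$ times the standard form in $\zeta$. Assume that:
\begin{itemize}
\item $\partial_\zeta H_0=0$ on an analytic graph $\zeta=\zeta_0(X;K)$;
\item $\bar H=H_0(X,\zeta_0;K)$ has a good orbit $\bar X$;
\item at each point of this orbit $\mathbb J\partial_\zeta^2H_0$ has simple eigenvalues $\pm i\Omega_j$, with $0<\Omega_1<\Omega_2<\cdots$.
\end{itemize}
Then, along a sequence $\eta\to0$, $H_\eta$ has good orbits converging to $(\bar X,\zeta_0(\bar X))$, uniformly in $\varphi_0$.
\end{lemma}

\begin{proof}
\emph{Approximate orbits.} The equations are $\dot X=\mathbb J\partial_XH_\eta$ and $\eta\dot\zeta=\mathbb J\partial_\zeta H_\eta$. Using the implicit function theorem, define graphs $\zeta_k(X)$ by
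\[
\mathbb J\partial_\zeta H_\eta(X,\zeta_{k+1})=\eta\,d\zeta_k\,\mathbb J\partial_XH_\eta(X,\zeta_k).
\]
By induction $\zeta_{k+1}-\zeta_k=O(\eta^k)$, so the vector field is tangent to the graph of $\zeta_9$ up to $O(\eta^8)$. Restricting $H_\eta$ and the symplectic form to this graph gives an analytic perturbation of $\bar H$. Its good orbits form an analytic family and solve the full equations up to $O(\eta^8)$.

\emph{Linearization.} Along such an orbit, in the variables $X$ and $\zeta-\zeta_9(X)$, the variational equation is, up to $O(\eta^8)$,
\[
\dot{\delta X}=B\,\delta X+B'\,\delta\zeta,\qquad\dot{\delta\zeta}=(\eta^{-1}A+B'')\,\delta\zeta,\qquad A=\mathbb J\partial_\zeta^2H_\eta .
\]
All the matrices are periodic and have limits as $\eta\to0$, and $B$ tends to the linearization of $\bar H$. The eigenvalues of $A$ remain simple, hence imaginary. Diagonalize $A$ by a periodic complex matrix. Since its eigenvalues are distinct and nonzero, a periodic change of variables $\mathrm{Id}+O(\eta)$ then removes $B'$ and the off-diagonal part of $B''$, up to $O(\eta)$.

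It follows that the propagator is bounded over one period, uniformly in $\eta$. Moreover the monodromy is conjugate, by matrices that are bounded together with their inverses, to
\[
\diag\big(\bar M,\ m_j^\pm e^{\pm i\Phi_j(\eta)/\eta}\big)+o(1).
\]
Here $\bar M$ is the monodromy of $\bar X$, the $m_j^\pm$ are nonzero constants, and $\Phi_j(\eta)$ is the integral of the $j$th frequency of $A$ over a period.

\emph{Choice of $\eta$.} We have $0<\Phi_1(0)<\Phi_2(0)<\cdots$ and $\eta\Phi_j'(\eta)\to0$. Thus each phase $\Phi_j/\eta$, $(\Phi_j+\Phi_k)/\eta$ and $(\Phi_j-\Phi_k)/\eta$, $j\neq k$ in the last case, has a derivative in $1/\eta$ with a nonzero limit. The set of $1/\eta$ where such a phase is within $c$ of a given value modulo $2\pi$ has upper density $O(c)$. So along a sequence $\eta\to0$ the arguments of the numbers $m_j^\pm e^{\pm i\Phi_j/\eta}$ stay a fixed distance from one another and from those of the eigenvalues of $\bar M$.

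\emph{Exact orbits.} Along this sequence the return map $P$ on an energy level has $\mathrm{Id}-dP$ boundedly invertible at the approximate orbit. Let the initial point, $K$ and the energy vary in complex balls of radius $\eta^2$. There the linearized equations change by $O(\eta)$, and the second derivatives of $P$ in the initial point are $O(1/\eta)$. The contraction principle gives exact periodic orbits at distance $O(\eta^8)$, holomorphic in $K$ and the energy.

Their actions differ from the approximate ones by $O(\eta^7)$, hence by $O(\eta^3)$ in $C^2$ by Cauchy's estimates. Therefore $\nabla^2h$ converges to the Hessian associated with $\bar H$. The nontrivial multipliers have distinct nonzero arguments. Since the spectrum is invariant under $\lambda\mapsto1/\bar\lambda$, they have modulus one.
\end{proof}

\subsection{Cancelling the twist}
Let $W_e=72(I_{d_{e,1}}\cdots I_{d_{e,6}})^{1/2}$ and
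\[
U(I)=6L^3-9L\sum I_j^2+4\sum I_j^3+\sum W_e .
\]
For a function $f$ on the edges, let $\partial f$ be the net inflow at the nodes. Let $\mathcal X=\R^\cM/\operatorname{span}(\ell'_e)$. The coordinates of the modes $a_e,b_e$ and of the nodes are well defined on $\mathcal X$.

\begin{lemma}\label{base}
For all small $g_e>0$ and $s_e\in\R$ there is a point $I^0$ with $L=1$, whose actions vanish on the nodes and on $a_e,b_e$ and are positive elsewhere, such that:
\begin{itemize}
\item[(a)] $dU(I^0)$ vanishes on $\Gamma$, and $72(I^0_{c_e}I^0_{d_{e,1}})^{1/2}=g_e$.
\item[(b)] $U''=U''(I^0)$ is analytic in $(g_e^{1/3},s_e)$ and nondegenerate, up to $g=s=0$. It is diagonal and negative on the vectors $\ell_e'$. The numbers $\Omega_e=(-W_eU''(\ell'_e,\ell'_e))^{1/2}$ satisfy $\Omega_e/g_e\to c_0$ as $(g,s)\to0$, for an absolute constant $c_0>0$.
\item[(c)] Let $Q$ be the nondegenerate form on $\mathcal X$ obtained by taking the critical value of $U''$ along the $\ell'_e$. Then
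\[
Q\Big(\sum f_e\ell_e\Big)=-18|\partial f|^2+\sum s_ef_e^2 ,
\]
and $Q(c_e-o,\ell_{e'})$ is nonzero exactly when $e=e'$.
\end{itemize}
\end{lemma}

\begin{proof}
We use $I_o$ to impose $L=1$. On this hyperplane $U=6+\sum\phi(I_j)+\sum W_e$, with $\phi(I)=4I^3-9I^2$, so we may treat each edge separately. Dropping the index $e$, we put
\[
I_{d_1}=I_{d_2}=I_{d_3}=\rho,\quad I_{d_4}=\lambda_1\nu,\quad I_{d_5}=I_{d_6}=\nu,\quad I_c=\lambda_2\rho,\qquad\rho=(18/w)^2\lambda_1\nu^3 ,
\]
so that $W=4w\rho^2$. The following quantities are analytic in $(\nu,w,\lambda_1,\lambda_2)$ up to $\nu=0$. First,
\[
\nu^{-1}dU(\ell')=-18(\lambda_1-2)+O(\nu),\qquad\rho^{-1}dU(\ell)=18(1+\lambda_2)-2w+O(\nu).
\]
Next, the Hessian of $W$ has entries $W(1-2\delta_{ij})/(4I_iI_j)$. At $\nu=0$ these equal $w(1-2\delta_{ij})$ on $d_1,d_2,d_3$ and vanish elsewhere. The nodes contribute the term $-18|\partial f|^2$ in (c). Leaving them out, we find at $\nu=0$
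\[
U''(\ell,\ell)=-72-w,\qquad U''(\ell,\ell')=-18-3w,\qquad U''(\ell',\ell')=-108-5w .
\]
The coefficient of $f^2$ in $Q$ is therefore
\[
-72-w+\frac{(18+3w)^2}{108+5w}+O(\nu)=\frac{4(w^2-90w-1863)}{108+5w}+O(\nu).
\]
The leading term has a simple zero at $w_*=45+36\sqrt3$. By the implicit function theorem near $(w,\lambda_1,\lambda_2)=(w_*,2,w_*/9-1)$, we can make $dU(\ell)=dU(\ell')=0$ and this coefficient equal to $s$, for all small $(\nu,s)$. Since $g=72\rho\sqrt{\lambda_2}$, the number $\nu$ is analytic in $(g^{1/3},s)$. Also $\Omega=2\rho\,(w(108+5w)+o(1))^{1/2}$. The last claim in (c) holds because $U''(c-o,\ell')=0$ and $U''(c-o,\ell)=-\phi''(I_c)$.

It remains to check nondegeneracy at $g=s=0$. In the coordinates $L$ and $(I_j)_{j\ne o}$, with $L'=L-I_o$, the polynomial part of $U$ is
\[
L^3+6L^2L'+3LL'^2-4L'^3+\sum_{j\ne o}(4I_j^3-9LI_j^2).
\]
Hence $U''=6(dL+2dL')^2-18\,dL'^2+Q'$. The matrix $Q'$ equals $w_*\mathbf 1\mathbf 1^T-(18+2w_*)\mathrm{Id}$ on each triple $d_1,d_2,d_3$, and $-18$ on the other modes $j\neq o$. It is invertible. Each triple contributes $3/(w_*-18)<1/18$ to $\langle\mathbf 1,Q'^{-1}\mathbf 1\rangle$, and each other mode contributes $-1/18$. So this number is negative, and $Q'-18\,\mathbf 1\mathbf 1^T$ is invertible.
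\end{proof}

Now put $I=I^0+\eta J$ and $\theta_e'=\eta\vartheta'_e$. By (a), the term $dU(I^0)J$ depends only on $K$. Up to an affine function of $K$,
\[
\eta^{-2}Z_\cG=\frac12U''(J)-\frac12\sum W_e\vartheta_e'^2+\sum g_e(J_{a_e}J_{b_e}J_{e^-}J_{e^+})^{1/2}\cos\theta_e+O(\eta).
\]
After dividing the symplectic form by $\eta$, the pairs formed by $\vartheta'_e$ and the $\ell'_e$-component of $J$ have weight $\eta$. Their frequencies are the $\Omega_e$. Lemma \ref{fast} gives the following.

\begin{lemma}\label{red2}
Assume that the $\Omega_e$ are distinct. Every good orbit of
\[
H_2=\frac12Q(J)+\sum_eg_e(J_{a_e}J_{b_e}J_{e^-}J_{e^+})^{1/2}\cos\theta_e,\qquad J\in\mathcal X,
\]
with $J_{a_e},J_{b_e},J_{e^\pm}>0$ is the limit, in the variables $J$, of good orbits of $Z_\cG$.
\end{lemma}

\subsection{Locking the phases}
Let $e_0$ be the edge $T_m\to T_0$, and let $e_j$ be the last edge of the spoke $j\ge1$. The other edges form a spanning tree $\cT$. The flows with $\partial f=0$ are parametrized by $p_j=f_{e_j}$, $0\le j\le m$, as follows:
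\[
f_e(p)=\begin{cases}p_j&\text{on the spoke }j\ge1,\\-(p_1+\dots+p_m)&\text{on the spoke }0,\\p_0-(p_i+\dots+p_m)&\text{on }T_{i-1}\to T_i,\\p_0&\text{on }e_0.\end{cases}
\]
Let $A_e(p)=f_e(p)+1+\kappa$ on the spoke $0$, and $A_e(p)=f_e(p)$ elsewhere. Given $\gamma,\gamma_0,\dots,\gamma_m>0$ and $\bar s_e\in\R$, consider the following Hamiltonian, with parameters $D\in\R^{m+1}$:
\begin{equation}\label{H1}
H_1(p,q;D)=\gamma_0p_0\cos q_0+\sum_{j=1}^m\gamma_j\sqrt{p_j(p_j+\gamma)}\cos q_j+\frac12\sum_e\bar s_ef_e(p)^2+D\cdot p .
\end{equation}

\begin{lemma}\label{red1}
Suppose that the $\gamma_j$ are distinct and that $H_1$ has a good orbit on which all the $A_e$ are positive. Then there is a sequence of values $(g,s)\to0$, with distinct $\Omega_e$, for which $H_2$ has good orbits. On them $J_v\to\kappa$ at the nodes, $J_{a_e}\to A_e(p)$ and $J_{b_e}\to A_e(p)$, except that $J_{b_{e_j}}\to p_j+\gamma$ for $j\geq1$.
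\end{lemma}

\begin{proof}
For small $\beta>0$ we take
\[
g_e=\beta^4\bar g_e\quad(e\in\cT),\qquad g_{e_j}=\beta^6\gamma_j/\kappa,\qquad s_e=\beta^6\bar s_e,
\]
with distinct $\bar g_e>0$ to be chosen. By Lemma \ref{base}(b) the $\Omega_e$ are distinct, and $Q=Q_\beta$ is analytic in $\beta^{1/3}$.

Let $\mathcal C\subset\mathcal X$ be the space of the vectors $P(p)=\sum f_e(p)\ell_e$, and let $\mathcal Y=\operatorname{span}(\ell_e:e\in\cT)$. The form $Q_0$ is negative definite on $\mathcal Y$, and its radical on $\mathcal C\oplus\mathcal Y$ is $\mathcal C$. So $\mathcal C$ is also the radical of $Q_0$ on $(\mathcal C\oplus\mathcal Y)^\perp$. We can therefore choose, analytically in $\beta^{1/3}$:
\begin{itemize}
\item a subspace $\mathcal K$ of the $Q_\beta$-orthogonal of $\mathcal C\oplus\mathcal Y$ which, at $\beta=0$, is a complement of $\mathcal C$ in that orthogonal;
\item a linear map $D\mapsto V(D)\in\mathcal X$ with $Q_\beta(V(D),P(p))=D\cdot p$ and $V(D)\perp\mathcal Y$.
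\end{itemize}
Then $\mathcal X=\mathcal C\oplus\mathcal Y\oplus\mathcal K\oplus\operatorname{Im}V$, and $Q_0$ is nondegenerate on $\mathcal K$.

Choose $J^0$ so that the coordinates of $J^0+P(p)$ on the nodes and on $a_e,b_e$ are the limits in the statement. Adding multiples of the vectors $c_e-o$ and using Lemma \ref{base}(c), we also arrange that
\[
Q(J^0,\mathcal Y)=0,\qquad Q(J^0,P(p))=-\beta^4\kappa\sum_{e\in\cT}\bar g_ef_e(p).
\]
We now substitute
\[
J=J^0+P(p)+\beta^3\Big(\sum_{e\in\cT}y_e\ell_e+k\Big)+\beta^6V(D),\qquad\theta_e=\beta\vartheta_e\quad(e\in\cT),
\]
where $k\in\mathcal K$ and $D$ are the parameters. The angle $q_j$ conjugate to $p_j$ equals $\theta_{e_j}+O(\beta)$, and the symplectic form is $dp\wedge dq+\beta^4dy\wedge d\vartheta$.

A tree edge contributes $\beta^4\kappa\bar g_eA_e(p)(1-\beta^2\vartheta_e^2/2)+O(\beta^7)$ to $H_2$. The terms of order $\beta^4$ that depend on $p$ cancel against $Q(J^0,P(p))$. Thus, up to an affine function of the parameters,
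\[
\beta^{-6}H_2=H_1(p,q;D)+\frac12Q_0(k)-9|\partial y|^2-\frac\kappa2\sum_{e\in\cT}\bar g_eA_e(p)\vartheta_e^2+O(\beta^{1/3}).
\]
The given orbit is good for $H_1+\frac12Q_0(k)$. The squared frequencies of $(y,\vartheta)$ are the eigenvalues of $18\kappa\diag(\bar g_eA_e)\,\partial^T\partial$, and $\partial$ is injective on $\cT$. By the min--max principle these eigenvalues, taken in order, are comparable to the $\bar g_e$, with constants independent of the $\bar g_e$ and uniform along the orbit. They are therefore distinct if the ratios of the $\bar g_e$ are large. Lemma \ref{fast} applies with $\eta=\beta^4$.
\end{proof}

\subsection{The clock and the proof of Proposition \ref{orbit}}
Take $\gamma$ small, then $B$ large, then $\Lambda$ large. In \eqref{H1} put $\gamma_0=B/\Lambda$ and $\gamma_j=\gamma$ for $j\ge1$. Let $\bar s_e$ equal $-1/\gamma$ on one edge of the spoke $0$, $m/\Lambda$ on $e_0$, $-1/\Lambda$ on the other edges of the rim, and $0$ elsewhere.

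Set $p_0=\Lambda x$, $D_0=B\hat D/\Lambda$ and $\lambda_j(x)=jx+D_j-1/\gamma$. The terms in $x^2$ cancel. With $\mathcal V(p)=\gamma\sqrt{p(p+\gamma)}$ we get, up to a constant,
\[
H_1=Bx(\cos q_0+\hat D)+\sum_{j=1}^m\big(\mathcal V(p_j)\cos q_j+\lambda_j(x)p_j\big)-\frac1{2\gamma}\Big(\sum_{j=1}^mp_j-1\Big)^2+O(1/\Lambda).
\]
After dividing the symplectic form by $\Lambda$, the pairs $(p_j,q_j)$, $j\ge1$, have weight $1/\Lambda$. We work near $\hat D=2$ and near the values of $D_j$ for which
\[
\lambda_1(x)=x,\qquad\lambda_j(x)-\lambda_{j-1}(x)=x-x_j,\qquad x_j=2-\cos\frac{\pi(j-1)}m\quad(2\le j\le m).
\]
As the $x_j$ increase strictly, no three of the lines $\lambda_j$ meet at a point.

\emph{The fast system.} At $q_1=\dots=q_m=0$, the part depending on $(p_1,\dots,p_m)$ is a strictly concave function $G$ on the positive orthant. It tends to $-\infty$ at infinity, and $\mathcal V'(0)=+\infty$. So it has a unique interior maximum $p^*(x)$. The maximum value $G^*$ satisfies $\partial_D^2G^*=(-\partial_p^2G)^{-1}>0$, where the derivatives are taken in $D_1,\dots,D_m$.

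The squared frequencies at this point are the eigenvalues of
\[
\diag\big(-\mathcal V\mathcal V''(p^*_j)\big)+\gamma^{-1}vv^T,\qquad v_j=\mathcal V(p_j^*)^{1/2}>0 .
\]
We have $-\mathcal V\mathcal V''=\mathcal V'^2-\gamma^2$ and $0<\mathcal V'(p_j^*)=\gamma^{-1}(\sum p^*_i-1)-\lambda_j(x)$. So at most two entries of the diagonal matrix take any given value. A multiple eigenvalue would have an eigenvector orthogonal to $v$, and would thus equal such an entry. All its eigenvectors would then be orthogonal to $v$ and supported on at most two indices, which leaves one dimension. Hence the frequencies are simple.

\emph{The slow system.} It is $\bar H=Bx(\cos q_0+\hat D)+G^*(x)$. The level curves of $x(\cos q_0+\hat D)$ in $x>0$ are periodic orbits with energy $E\sqrt{\hat D^2-1}$. For $\hat D=2$ and energy $3$, the equations give $\ddot x=6-3x$ and $x=2-\cos\varphi_0$. For large $B$ the nearby orbits of $\bar H$ have
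\[
h=BE\sqrt{\hat D^2-1}+\langle G^*\rangle+O(1/B)\qquad\text{in }C^2,
\]
where the brackets denote the average over $\varphi_0$. The block of $\nabla^2h$ in $(E,\hat D)$ is $B$ times an invertible matrix, plus $O(1)$. The block in $(D_1,\dots,D_m)$ tends to a positive definite matrix, and the mixed entries are bounded. So the orbit is good.

\emph{Conclusion.} Lemma \ref{fast} gives good orbits of $H_1$, for suitable large $\Lambda$, close to $x=2-\cos\varphi_0$, $p_j=p_j^*(x)$. As $\gamma\to0$ we have $\sum p_j^*\to1$, and the limit points of $p^*(x)$ maximize $\sum\lambda_j(x)p_j$ over the simplex, uniformly for bounded $x$. At $x=2-\cos\varphi_0$, the largest $\lambda_j$ is attained only when $(j-1)/m\le|\varphi_0|/\pi\le j/m$. So for small $\gamma$ the vector $p^*$ is uniformly close to some $\bar p(\varphi_0)$ as in the Proposition.

All the $A_e$ are positive on the orbit. Indeed they are close to $\kappa$ on the spoke $0$, and of order $\Lambda$ on the rim. We perturb the $\gamma_j$ slightly to make them distinct, and apply Lemmas \ref{red1} and \ref{red2}. \qed

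\subsection{Melnikov conditions}\label{mel}
Fix an orbit given by Proposition \ref{orbit}, and identify $\Z^\cM/\Gamma$ with $\Z^{n-1}$.

\emph{Internal modes.} For each $K$, the nearby periodic orbits fill a symplectic cylinder with action-angle variables $(E,\varphi_0)$. Its symplectic normal bundle is invariant under the linearized flow. Since the multipliers are simple and of modulus one, Floquet's theorem gives a periodic symplectic frame, analytic in $(K,E)$, in which this flow is a rotation. By the relative Darboux theorem the frame extends to analytic symplectic coordinates. This change of variables is exact, because $E$ is the action. It therefore lifts to the unreduced space, by a correction of the angles $\varphi'\in\T^{n-1}$ conjugate to $K$. With $\mathcal I=(E,K)$ we obtain
\[
Z_\cG=h(\mathcal I)+\sum_i\Theta_i(\mathcal I)|z_i|^2+O(|z|^3),\qquad u_j=e^{i[j]\cdot\varphi'}U_j(\varphi_0,\mathcal I,z),
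\]
where $[j]$ is the class of $j$ modulo $\Gamma$.

As $\det\nabla^2h\ne0$, we may take $\xi=\nabla h$ as a parameter in a small ball $\cO$ and write $\mathcal I=\mathcal I(\xi)+y$. The internal modes $z_i$ have charge $0$, and each forms a block. For $\ell=(\ell_0,g)$ we put $\tq(\ell)=\tq(g)$.

\emph{External modes.} Let $\cS$ be as in Lemma \ref{structure}. Join two sites $k\neq k'$ outside $\cS$ when that Lemma couples them. There are at most $|\cM|^4$ such pairs. Choose a root $k_*$ in each connected component. Adding the classes $g$ along paths, we get for each $k$ in the component a class $g_k$ with
\[
(1,k,k^2)=(1,k_*,k_*^2)+\tq(g_k).
\]
Its size is bounded in terms of $|\cM|$. If $C_*$ is large, (A1) shows that $g_k$ does not depend on the path.

Substitute $u_k=e^{ig_k\cdot\varphi'}z_k$, with the corresponding correction of $y$, which is quadratic in $z$. All the $z_k$ of the component now have the charge of the root. On $y=0$, $z_i=0$, their quadratic Hamiltonian, apart from $H^{(2)}$, is a Hermitian form that depends only on $\varphi_0$, $\xi$ and the set $\{g_k\}$. There are finitely many possible sets $\{g_k\}$, in a list independent of $\cS$. All isolated sites correspond to the set $\{0\}$.

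For each set in the list the monodromy is unitary. After shrinking and recentering $\cO$, it has an analytic logarithm with eigenvalues of constant multiplicity. Floquet's theorem then gives a unitary change $z\mapsto\mathcal U(\varphi_0;\xi)z$, completed by a correction of $y_0$, that makes the form constant and diagonal.

All the normal frequencies $\Theta_j(\xi)$, internal or external, now belong to a finite list of analytic functions independent of $\cS$. Let $M$ bound their norms $|\cdot|^\cO$. Shrink $\cO$ again, so that each of the finitely many divisors with $|\ell|\le8(M+1)$ formed from this list either vanishes identically or has modulus at least some $\alpha>0$. Finally, fix $C_*$ so large that (A1) and (A2) apply to all these $\ell$.

\emph{Blocks.} Call two external modes $j,j'$ equivalent if some monomial $e^{i\ell\cdot\varphi}z_j\bar z_{j'}$ has zero charge and identically zero divisor. This is an equivalence relation. The vector $\ell$ is unique and $|\ell|\le2M$, since the $\Theta_j$ are $M$-Lipschitz. Two distinct isolated sites are never equivalent: they have the same $\Theta$, which forces $\ell=0$, and different momenta. Thus only boundedly many modes lie in nontrivial classes.

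Choose a representative $j'$ in each class, and replace each $z_j$ of the class by $e^{i\ell\cdot\varphi}z_j$, again correcting $y$. The modes of a class then share their charge and frequency. These classes are the external blocks. The charge of each is $(1,k,k^2)$ for some $k\notin\cS$.

\begin{lemma}\label{melnikov}
Item {\rm(iii)} of Proposition \ref{nf} holds.
\end{lemma}

\begin{proof}
Take a monomial as in (iii), with $\ell=(\ell_0,g)$. Its whole charge is zero. We must show that its divisor does not vanish identically.

If it has no external factor, then $g=0$ by (A1). The divisor is then $\ell_0\xi_0\pm\Theta_i\pm\Theta_{i'}$, with zero, one or two terms $\Theta$. It is nonzero, because $\xi_0\ne0$ and the multipliers $e^{\pm2\pi i\Theta_i/\xi_0}$ are simple and different from $1$.

If it has exactly one external factor, or two with the same sign, then (A2) applied to $\pm g$ shows that their momenta lie in $\cS$. This is impossible.

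If it has two external factors of opposite signs and the divisor vanishes identically, the two modes lie in the same block and $\ell=0$. The monomial is then normal, contrary to the assumption.
\end{proof}

\subsection{Proof of Proposition \ref{nf}}\label{proofnf}
We make the choices in the following order.
\begin{enumerate}
\item The wheel and the reference wave numbers, as in Subsection \ref{wheel}.
\item A small $\kappa$, and the orbit and $\eta$ of Proposition \ref{orbit}.
\item The ball $\cO$ and the constants $M,\alpha,C_*$, as in Subsection \ref{mel}.
\item Rational wave numbers $k_j$ from Lemma \ref{arith}, very close to the reference values on the high modes and to $0$ on the low ones.
\end{enumerate}
Let $N_0$ be a common denominator of the $k_j$, and let $\cS=\{Nk_j\}$. We define $\Xi$ as the composition of the Birkhoff map with the changes of variables of Subsection \ref{mel}. Then (H) holds with $d$ independent of $N$, and (iii) is Lemma \ref{melnikov}.

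The changes of variables of Subsection \ref{mel} belong to a finite list independent of $N$. The sites in $\cS$ are $O(N)$, and the momentum of an external mode differs by $O(N)$ from the wave numbers it involves. So $\Xi$ is bounded uniformly in $N$ on a fixed complex domain, for the weight $\varrho$ and for the weight $0$.

In the new variables $H^{(2)}$ is $\te(y)+\sum\te_j|z_j|^2$ plus a constant. The mass and momentum have the same form, so only admissible monomials occur. By \eqref{bnf} and Lemma \ref{structure} the Hamiltonian has the form (ii). The two parts $W$ and $R/\e$ are bounded and analytic for $(\varphi,y,\xi)$ in a fixed complex domain and $(z,\bar z)$ in an unweighted $\ell^1$ ball of some radius $r'$. By Cauchy's estimates and polarization, their symmetric coefficients of order $q$ in $z$ are $O((e/r')^q)$. This gives the bounds in (ii), after decreasing $s_0$ and $r$.

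For (i), put $c_1=1/(\eta Y)$. Up to $O(\e)$, the sum to be estimated is $c_1\sum_j\psi(|k_j|)I_j$, evaluated on a periodic orbit arbitrarily close to that of Proposition \ref{orbit}. The low modes contribute as little as we wish, since their actions were fixed before their wave numbers and $\psi(0)=0$. The high modes contribute
\[
\sum_{j=1}^m\bar p_j(\varphi_0)\,\frac1Y\sum_{e\in\cE_j}\big(\psi(|k_{a_e}|)+\psi(|k_{b_e}|)\big)+O(\kappa),
\]
with a constant that depends only on the first choice. By \eqref{atoms} and the choice of $\bar k$, the main term is within $\delta/4$ of $\int\psi\,d\mu_{|\varphi_0|/\pi}$. \qed

\section{KAM theorem}

In this Section all constants depend only on the quantities listed in Proposition \ref{kam}.

\subsection{Technical set-up}

\begin{lemma}\label{algebra}
Let all the widths below lie in $[s_0/2,s_0]$, and let $\ad_FG=\{G,F\}$.
\begin{itemize}
\item[(i)] For $s<s_1,s_2$ we have $|\{F,G\}|_s\le C(s_1-s)^{-1}(s_2-s)^{-1}|F|_{s_1}|G|_{s_2}$.
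\item[(ii)] We have $|\ad_F^kG|_{s-2\varsigma}\le k!\,(C\varsigma^{-2}|F|_s)^k|G|_{s-\varsigma}$.
\item[(iii)] The vector field of $F$ is analytic on $\mathcal D$ and bounded there by $C|F|_s$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix the indices $(\ell,h,q)$ in $F$ and $(\ell',h',q')$ in $G$. The bracket in $(\varphi,y)$ produces a factor at most $|\ell||h'|+|\ell'||h|$. In the bracket in $z$, once the remaining indices are given, admissibility determines the momentum of the contracted mode. By (H) there are at most $d$ such modes, so the factor is at most $2dqq'$. Symmetrizing the coefficients does not increase their supremum. These factors are absorbed by the loss of width, which proves (i).

Item (ii) follows by applying (i) $k$ times, with loss $\varsigma/k$ in the width of $G$, and using $k^k\le e^kk!$. For (iii), the same count applies to the index of the component. Its weight is controlled by $|\tp_j|\le|\tp(\ell)|+\sum|\tp_{j_i}|$ and $\varrho|\tp(\ell)|\le s_0|\ell|/8$.
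\end{proof}

\subsection{The iterative algorithm}
Let $s_\nu=s_0(1+2^{-\nu})/2$. Suppose that, on a set $\cO_\nu\subset\cO$, the Hamiltonian has been brought to the form $\cN_\nu+R_\nu+W_\nu$, where:
\begin{itemize}
\item $\cN_\nu-\cN$ is normal, with norm at most $\e^{1/2}$;
\item $R_\nu$ has degree at most $2$, and $\epsilon_\nu=|R_\nu|_{s_\nu}$;
\item $W_\nu$ has only terms of degree at least $3$, and $|W_\nu|_{s_\nu}\le|W|_{s_0}+1$.
\end{itemize}
This holds for $\nu=0$, with $\cO_0=\cO$ and $\epsilon_0\le C\e$. We drop additive constants throughout.

Consider the span of the monomials of degree at most $2$ with given $\ell$, $h$, blocks and signs. It has bounded dimension, and $\{\cdot,\cN_\nu\}$ acts on it as $i$ times a self-adjoint operator. The eigenvalues of the latter are the divisors
\begin{equation}\label{div}
(\sigma\e)^{-1}\mathtt E+\ell\cdot\xi^{(\nu)}(\xi)\pm\beta(\xi)\pm\beta'(\xi).
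\end{equation}
Here $\xi^{(\nu)}-\xi$ has small Lipschitz norm, and $\beta,\beta'$ are ordered eigenvalues of the blocks, with $|\beta|^{\cO_\nu},|\beta'|^{\cO_\nu}\le M+1$.

For $|\ell|\le8(M+1)$, the divisors of the monomials that are not normal are bounded below by $\min(\alpha/2,1)$. This follows from (iii) if $\mathtt E=0$, and from the smallness of $\e$ otherwise. We define $\cO_{\nu+1}\subset\cO_\nu$ by requiring that all divisors with $|\ell|>8(M+1)$ have modulus at least $2^{-\nu}\e^{1/24}|\ell|^{-n-1}$.

On $\cO_{\nu+1}$ the inverse operators have norm at most $C2^\nu\e^{-1/24}(1+|\ell|)^{n+1}$. The large term in \eqref{div} does not depend on $\xi$. So by the resolvent identity their Lipschitz norms are at most $C4^\nu\e^{-1/12}(1+|\ell|)^{2n+3}$.

Let $\Pi$ be the projection on degree at most $2$. We solve
\[
\{\cN_\nu,F\}+\Pi\{W_\nu,F\}+R_\nu=\widehat\cN
\]
for $F$ of degree at most $2$ and $\widehat\cN$ normal. Bracketing with $W_\nu$ raises the degree, so the equation is triangular and is solved successively in degrees $0$, $1$ and $2$. Each of the three stages loses a fixed fraction of $s_\nu-s_{\nu+1}$. At the width $(s_\nu+s_{\nu+1})/2$ we obtain
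\[
|F|+|\widehat\cN|+|\{\cN_\nu,F\}|\le C^{\nu+1}\e^{-1/4}\epsilon_\nu .
\]
The time-one flow of $F$ transforms the Hamiltonian into
\[
\cN_\nu+\widehat\cN+W_\nu+(1-\Pi)\{W_\nu,F\}+\sum_{k\ge1}\frac{\ad_F^kR_\nu}{k!}+\sum_{k\ge2}\frac{\ad_F^{k-1}\{\cN_\nu+W_\nu,F\}}{k!}.
\]
Put $\cN_{\nu+1}=\cN_\nu+\widehat\cN$. Let $R_{\nu+1}$ be the projection by $\Pi$ of the two series, and let $W_{\nu+1}$ be the rest. Lemma \ref{algebra} gives
\[
\epsilon_{\nu+1}\le C^{\nu+1}\e^{-1/2}\epsilon_\nu^2,\qquad|W_{\nu+1}-W_\nu|_{s_{\nu+1}}\le C^{\nu+1}\e^{-1/4}\epsilon_\nu .
\]
The numbers $a_\nu=C^{\nu+2}\e^{-1/2}\epsilon_\nu$ thus satisfy $a_{\nu+1}\le a_\nu^2$ and $a_0=O(\e^{1/2})$. For small $\e$ the Lie series converge and the induction continues indefinitely. The norms of the generating functions, and of the corrections to $\cN_\nu$ and $W_\nu$, have sum $O(\e^{3/4})$.

\subsection{Proof of Proposition \ref{kam}}\label{proofkam}
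For $\xi\in\bigcap\cO_\nu$, Lemma \ref{algebra}(iii) shows that the composition of the flows converges on $\mathcal D/2$ to a map $\Phi$ with the required properties. It remains to estimate the measure.

Fix $\nu$ and $\ell$ with $|\ell|>8(M+1)$. A divisor \eqref{div} can be small only if $|\mathtt E|\le C|\ell|$. For given $\ell$ and $\mathtt E$ there are boundedly many divisors, uniformly in $N$. This is clear from momentum conservation and (H) if there is at most one external factor. With two external factors, of momenta $k$ and $k'$, the numbers $k\pm k'$ and $k^2\pm k'^2$ are given. They leave at most two pairs $(k,k')$, unless the signs are opposite and $k=k'$. In that last case either both modes are exceptional, or they coincide and form a block of size one, and then the divisor is that of $e^{i\ell\cdot\varphi}$.

Along each line parallel to $\ell$, a divisor varies on $\cO_\nu$ at a rate at least $\frac34|\ell|-2(M+1)\ge|\ell|/2$. By Fubini's theorem, the set it removes has measure at most $C2^{-\nu}\e^{1/24}|\ell|^{-n-2}$. Summing over $\mathtt E$, $\ell$ and $\nu$ gives
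\[
\Big|\cO\setminus\bigcap_\nu\cO_\nu\Big|\le C\e^{1/24}\sum_\nu2^{-\nu}\sum_{\ell\neq0}|\ell|^{-n-1}=O(\e^{1/24}).
\]
Finally, $\xi^{(\infty)}$ is Lipschitz-close to the identity. The parameters with a rationally dependent frequency therefore form a null set, and we remove it to obtain $\cO_\e$. \qed

\end{document}
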